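\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\H{\mathcal H}
\def\D{\mathcal D}
\def\O{\mathcal O}
\def\re{\mathrm{Re}\,}

\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title[Singular sets of Lagrangian mean curvature flow]{Singular sets of Lagrangian Mean Curvature Flow: small
Lagrangian angle case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the size of the singular set of Lagrangian mean curvature flow at the first singular time. Our first result
(Theorem A) is that every compact connected planar set is the singular set of a flow of immersed Lagrangian discs in a
ball of $\C^2$, whose Lagrangian angle tends to zero and whose boundary moves smoothly up to the singular time. Hence
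singularities of almost-calibrated surfaces need not be isolated and, in every dimension $n\geq 2$, a smooth flow in a
ball can become singular at {\em every} point of its $n$-dimensional limit. The same happens for immersed hypersurfaces.

Our second result (Theorem B) applies to surfaces with bounded genus, bounded area ratios, and small Lagrangian angle in
any Calabi-Yau surface, closed ones included. It states that a compact singular set has only {\em finitely many}
connected components. Together, the two theorems determine which compact planar sets are singular sets in this class.
\end{abstract}
\maketitle

\section{Introduction}

A basic question about mean curvature flow is how large its singular set can be. Brakke \cite{brakke} proved almost
everywhere regularity for flows of unit density, and Ecker \cite[Chapter 5]{ecker} showed that the singular set at the
first singular time has measure zero under a hypothesis of area continuity and unit density. White's regularity and
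stratification theorems \cite{white, strat} bound its dimension when planes of higher multiplicity do not occur as tangent
flows. These results are local, and it is natural to ask whether, for a flow that is smooth before the singular time, the
assumption on the multiplicity can be dropped. Bamler and Kleiner \cite{BK} removed it for closed embedded surfaces in
$\R^3$. For minimal submanifolds no such assumption is needed, by Almgren's theorem \cite{almgren} in the area-minimizing
case and by a recent preprint \cite{openai} in the stationary case.

Almost-calibrated Lagrangians, which are central to the programs of Thomas and Yau \cite{TY} and of Joyce \cite{joyce},
are the class in higher codimension for which one hopes for the best answer. They have no type I singularities
\cite{wang, CL2}, and Neves \cite{neves} proved that their tangent flows are finite unions of Special Lagrangian cones.
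Neves and Tian \cite{NT} singled out the almost-calibrated condition as the one under which one should try to prove that
singularities of surfaces are isolated. Singularities modelled on multiplicity one cones have since been analyzed in
\cite{LSS, LS, gabor, SS}. Much less is known when the multiplicity is higher.

We show here that the local question has a negative answer, even when the Lagrangian angle is arbitrarily small. According
to Theorem A, any compact connected subset of a Lagrangian plane is the set of points where the curvature of some smooth
flow of Lagrangian discs blows up. This set can be an arc, a fractal, or a closed disc. Taking products gives singular
sets of positive $n$-dimensional measure in $\C^n$, and the method also applies to immersed hypersurfaces. Theorem B gives
the property that survives in place of isolatedness: when the angle is small, the singular set of a surface has finitely
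many connected components.

The scope of these results should be kept in mind. The flows in Theorem A are immersed and have a boundary, whose motion is
smooth up to the singular time but is chosen by us. They rule out any local theorem asserting that the curvature stays
bounded outside a set of measure zero. They do not decide whether a {\em closed} flow can have a singular set of positive
measure. Theorem B does apply to closed flows, but we prove it for small angle only and not for all almost-calibrated
surfaces.

Section \ref{prelim} fixes the terminology, and Section \ref{state} contains the statements together with the ideas behind
them. In Section \ref{basic} we write the flow in conformal coordinates, in a form that does not degenerate at branch
points. This is used to prove Theorem A in Section \ref{A} and to construct the hypersurfaces in Section \ref{examples}.
Theorem B is proven in Section \ref{B}. Two technical lemmas are left to the appendices.

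\section{Preliminaries}\label{prelim}

We write $z_j=x_j+iy_j$ for the coordinates of $\C^n$, and set $\omega=\sum dx_j\wedge dy_j$ and
$\Omega=dz_1\wedge\ldots\wedge dz_n$. On an oriented Lagrangian $L$ we have $\Omega_L=e^{i\theta}\mathrm{vol}_L$, where
$\theta$ is the {\em Lagrangian angle} \cite{HL}, and $L$ is {\em almost-calibrated} when $\cos\theta$ has a positive
lower bound. The same definitions apply in a Calabi-Yau manifold. All our submanifolds are immersed. Area, genus, and
connected components refer to the abstract manifold, while distances and balls refer to the ambient space.

In $\C^2$ we also use the coordinates
$$Z=x_1+ix_2,\quad \tilde Z=x_1-ix_2,\quad Y=y_1-iy_2,\quad \tilde Y=y_1+iy_2.$$
The metric is $dZ\,d\tilde Z+dY\,d\tilde Y$, the Lagrangian plane $\R^2$ is $\{Y=0\}$, and
\begin{equation}\label{forms}
2\omega=dZ\wedge dY+d\tilde Z\wedge d\tilde Y,\qquad
\re\Omega=\tfrac i2\bigl(dZ\wedge d\tilde Z+dY\wedge d\tilde Y\bigr).
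\end{equation}

A {\em mean curvature flow in an open set} $\O$ is a smooth family $(L_t)_{-T\leq t<0}$ of $n$-dimensional submanifolds
with normal velocity $H$, whose space-time track is properly immersed in $\O\times[-T,0)$. It is a {\em Lagrangian} mean
curvature flow if every $L_t$ is Lagrangian. Its {\em singular set} $S$ consists of the points $z\in\O$ such that the
second fundamental form is unbounded in $B_r(z)\times(-r^2,0)$ for every $r>0$. A surface $L$ has {\em area ratios bounded
by} $\Lambda$ if $\H^2(L\cap B_r(z))\leq\Lambda\pi r^2$ for all balls in $\O$ with $r\leq1$.

Given a point $u$ of a surface $L$, we denote by $\Sigma_r(u)$ the connected component of $L\cap B_r(u)$ that contains
$u$, and we set
$$\Theta(u,r)=\H^2(\Sigma_r(u))/\pi r^2.$$
A ball in a Calabi-Yau surface is called {\em $\varepsilon$-Euclidean} if, after rescaling it to radius one, its metric
and $\Omega$ are $\varepsilon$-close in $C^3$ to those of $\C^2$ in some normal coordinates.

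Two standard facts will be used repeatedly. First, if $L$ is a Lagrangian surface with $|\theta|\leq 1$, properly immersed
in a nearly Euclidean ball $B_r(u)$, then
\begin{equation}\label{lower}
\Theta(u,r)\geq c_0
\end{equation}
for a universal $c_0>0$. This follows from the isoperimetric inequality for almost-calibrated Lagrangians
\cite[Section 7]{neves}, whose proof only uses that $\re\Omega$ is closed.

Second, let $L^i$ be properly immersed Lagrangian surfaces with locally bounded area and $\sup|\theta_i|\to0$, in ambient
spaces that converge to an open subset of $\C^2$. A subsequence converges, both as currents and as measures, to an integral
cycle calibrated by $\re\Omega$. By \eqref{forms} and King's theorem \cite{king}, the limit is a {\em holomorphic chain},
that is, a locally finite sum of complex curves in the coordinates $(Z,Y)$ with positive integer multiplicities. By
\eqref{lower}, every limit of points of $L^i$ lies in its support. The area ratios of a holomorphic chain are
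nondecreasing in the radius and its densities are integers. If the area ratios about the origin are constant, the chain is
a sum of complex lines through the origin.

\section{Statement of results}\label{state}

\begin{thma}
Let $K$ be a nonempty compact connected subset of $\R^2\cap B_1(0)$. There is a Lagrangian mean curvature flow
$(L_t)_{-T\leq t<0}$ of discs in $B_1(0)\subset\C^2$ such that
\begin{itemize}
\item[(a)] the singular set is $K$;
\item[(b)] $\sup_{L_t}|\theta|$ tends to zero as $t\to0$;
\item[(c)] $L_t$ converges, as a measure, to $\R^2$ with multiplicity two, and its area ratios are bounded by $2+o(1)$;
\item[(d)] near $\partial B_1(0)$, $L_t$ is the graph over $\R^2$ of a two-valued function that extends smoothly, in space
and time, up to $t=0$.
\end{itemize}
\end{thma}

We can take $K$ to be a closed disc, multiply by $\R^{n-2}$, restrict to a smaller ball and a shorter time interval, and
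rescale. This gives

\begin{cor}\label{everywhere}
For every $n\geq2$ and $\varepsilon>0$ there is a Lagrangian mean curvature flow in the unit ball of $\C^n$, with
$|\theta|\leq\varepsilon$ and bounded area, which converges to $\R^n$ with multiplicity two and is singular at every point
of $\R^n\cap B_1(0)$.
\end{cor}

\begin{rmk}
\
\begin{itemize}
\item[1)] The constant $2$ in (c) is optimal. If all Gaussian densities are smaller than $2$, the singular set has
dimension at most $n-1$ by \cite{white, strat}.
\item[2)] In Section \ref{examples} we prove the analogue of Corollary \ref{everywhere} for immersed hypersurfaces of
$\R^{n+1}$, with multiplicity three.
\end{itemize}
\end{rmk}

Here is an informal description of the flow. For small $a$, the Special Lagrangian parabola $Y^2=a^2(Z-p)$ looks like a
double cover of $\R^2$ branched at $p$, and its curvature is concentrated at the tip. We want $a(t)$ to tend to zero while
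the tip $p(t)$ runs faster and faster around $K$. That a tip can travel at high speed is already visible in the translating
solutions of Joyce, Lee, and Tsui \cite{JLT}. To first order, the flow is the graph of the gradient of a two-valued
solution of the heat equation
$$\re\sum_{j,k\geq0}c_{jk}(t)\,\zeta^{j+3/2}\bar\zeta^{\,k},\qquad \zeta=Z-p(t).$$
The equation determines all the coefficients from $p$ and the $c_{j0}$, and it places no restriction on these functions. As
in the examples of Tychonoff \cite{tych} and Jones \cite{jones}, the series can converge and vanish at $t=0$ if the data
decay fast enough.

This linearization is not valid at the tip, where the surface is vertical. We therefore use a conformal parametrization.
The flow then becomes a polynomial system which is regular at branch points and can be solved outwards from the tip.

In Theorem A a single moving tip accounts for the whole singular set, which is why that set is connected. The next theorem
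shows that, when the angle is small, disconnected singular sets are very restricted.

\begin{thmb}
Given $\Lambda$ and $g$ there is $\varepsilon>0$ with the following property. Let $(L_t)_{-T\leq t<0}$ be a Lagrangian
mean curvature flow in an open subset of a Calabi-Yau surface, with genus at most $g$, area ratios bounded by $\Lambda$, and
$|\theta|\leq\varepsilon$. If the singular set is compact, then it has finitely many connected components.
\end{thmb}

For a closed surface in a compact Calabi-Yau surface the hypotheses only concern the initial condition. Indeed, the bound
on $\theta$ is preserved, the area ratios are controlled by Huisken's monotonicity formula, and $S$ is compact. Thus such a
flow cannot have infinitely many isolated singular points, and $S$ is finite whenever it is totally disconnected.

Applying Theorem A to each connected component and taking the disjoint union of the flows, we obtain from the two theorems

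\begin{cor}
For a nonempty compact set $K\subset\R^2\cap B_1(0)$ the following are equivalent.
\begin{itemize}
\item[i)] $K$ is the singular set of a Lagrangian mean curvature flow in $B_1(0)$ with bounded genus, bounded area ratios,
and $\sup_{L_t}|\theta|\to0$.
\item[ii)] $K$ has finitely many connected components.
\end{itemize}
\end{cor}

The obvious approach to Theorem B would be to bound the total curvature by the Gauss-Bonnet Theorem. This needs a bound on
$\int_{L_t}|H|^2$ along a sequence of times, which we do not have. Instead, we regard $u$ as a tip at scale $r$ if
$\Theta(u,r)>3/2$. The maximum principle shows that every open and closed part of $S$ has a tip nearby at {\em all} late
times. We then show that tips at widely separated distances from a point force changes in the topology of the surface, in
the spirit of the Riemann-Hurwitz formula, and that only a bounded number of such changes can occur.

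\section{Evolution Equations}\label{basic}

Let $F(w,t)$ be a family of conformal immersions of a domain of $\C$ into $\R^N$. We extend the Euclidean inner product
bilinearly to $\C^N$ and write $v=\bar w$. In this section and the next two, subscripts $w,v,t$ on a map or function denote
derivatives. We have $H=2F_{wv}/(F_w\cdot F_v)$, and the tangential part of a vector $X$ is
$$\frac{(X\cdot F_v)F_w+(X\cdot F_w)F_v}{F_w\cdot F_v}.$$
Hence the normal velocity equals $H$ if and only if
\begin{equation}\label{flow}
2F_{wv}=(F_w\cdot F_v)F_t-(F_t\cdot F_v)F_w-(F_t\cdot F_w)F_v.
\end{equation}

From now on $w$, $v$, and $t$ are independent complex variables in a domain
$$\D(R,c)=\{|w|<R,\ |v|<R,\ 0<|t|<c,\ |\arg(-t)|<c\},\qquad c\leq 1,$$
and $F$ is a holomorphic map into $\C^N$. Set $F^*(w,v,t)=\overline{F(\bar v,\bar w,\bar t\,)}$. We call $F$ {\em real} if
$F^*=F$. In this case, for real $t$, the {\em real slice} $w\mapsto F(w,\bar w,t)$ takes values in $\R^N$.

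The next two lemmas show that being conformal and being Lagrangian can both be checked on $\{v=0\}$.

\begin{lemm}\label{conformal}
Let $F$ be a real solution of \eqref{flow} with $F_w\cdot F_w=0$ on $\{v=0\}$. Then its real slices are weakly conformal,
and they move by mean curvature wherever they are immersions.
\end{lemm}
\begin{proof}
The inner product of \eqref{flow} with $F_w$ gives
$$(F_w\cdot F_w)_v=-(F_t\cdot F_v)(F_w\cdot F_w),$$
and so $F_w\cdot F_w$ vanishes identically.
\end{proof}

When $N=4$ we denote the components of $F$ by $(Z,\tilde Z,Y,\tilde Y)$. The function $\sigma$ below plays the role of
$\tan(\theta/2)$; compare the representation of Lagrangian surfaces in \cite{HR}.

\begin{lemm}\label{lagrangian}
Let $F$ be a real solution of \eqref{flow}, with $N=4$, whose real slices are immersions at $w=0$. Suppose there is a
holomorphic function $\sigma(w,t)$ with $\sigma(0,t)=0$ such that, on $\{v=0\}$,
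\begin{gather}
\tilde Z_w=-\sigma Y_w,\qquad \tilde Y_w=\sigma Z_w,\label{null}\\
4\sigma_w=(1+\sigma^2)\bigl(Z_w(Y_t-\sigma\tilde Z_t)-Y_w(Z_t+\sigma\tilde Y_t)\bigr).\label{sigma}
\end{gather}
Then $\omega(F_w,F_v)$ vanishes identically.
\end{lemm}
\begin{proof}
Note that \eqref{null} implies the hypothesis of Lemma \ref{conformal}. We first work on $\{v=0\}$. Set
\begin{align*}
D_1&=Y_v-\sigma\tilde Z_v, & X_1&=Y_t-\sigma\tilde Z_t,\\
D_2&=Z_v+\sigma\tilde Y_v, & X_2&=Z_t+\sigma\tilde Y_t,
\end{align*}
and let $\equiv$ denote equality up to a linear combination of $D_1$ and $D_2$ with holomorphic coefficients. Using
\eqref{null} we find
$$2F_w\cdot F_v\equiv(1+\sigma^2)(Z_w\tilde Z_v+Y_w\tilde Y_v),\qquad 2F_t\cdot F_v\equiv X_2\tilde Z_v+X_1\tilde Y_v,$$
$$Y_w-\sigma\tilde Z_w=(1+\sigma^2)Y_w,\qquad Z_w+\sigma\tilde Y_w=(1+\sigma^2)Z_w.$$
Substituting into \eqref{flow}, we obtain
\begin{align*}
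4(D_1)_w&\equiv\tilde Z_v\bigl((1+\sigma^2)(Z_wX_1-Y_wX_2)-4\sigma_w\bigr),\\
4(D_2)_w&\equiv-\tilde Y_v\bigl((1+\sigma^2)(Z_wX_1-Y_wX_2)-4\sigma_w\bigr).
\end{align*}
Both right hand sides vanish by \eqref{sigma}, and so $(D_1,D_2)$ solves a homogeneous linear ordinary differential equation
in $w$. At $w=v=0$ we have $\tilde Z_w=\tilde Y_w=0$ and thus, because $F$ is real, $Z_v=Y_v=0$. Hence $D_1=D_2=0$, and by
\eqref{forms}
$$2\omega(F_w,F_v)=Z_wD_1-Y_wD_2=0\quad\mbox{on }\{v=0\}.$$
Because $F$ is real, $\omega(F_w,F_v)$ also vanishes on $\{w=0\}$.

Near $w=0$ the real slices form a smooth mean curvature flow. Let $\kappa$ be the ratio of $\omega$ to the area form. It is
a constant multiple of $\omega(F_w,F_v)/(F_w\cdot F_v)$, and so its Taylor series in $(w,v)$ is divisible by $wv$. Along any
mean curvature flow of oriented surfaces in $\C^2$ we have $d\kappa/dt=\Delta\kappa+b\kappa$, where $b$ is quadratic in the
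second fundamental form \cite{CL1, wang}. In our coordinates this reads
$$\kappa_{wv}=b_1\kappa_t+b_2\kappa_w+b_3\kappa_v+b_4\kappa$$
with smooth coefficients. Suppose the Taylor series is not identically zero, and let $m$ be the lowest degree in $(w,v)$
that occurs for some $t$. The left hand side then has a nonzero term of degree $m-2$, whereas the right hand side starts in
degree at least $m-1$. This is impossible, and the lemma follows by analyticity.
\end{proof}

We say that a holomorphic function on $\D(R,c)$ is {\em negligible} if it is bounded by $C\exp(-\delta|t|^{-4})$ for some
positive constants $C$ and $\delta$. By the Cauchy estimates, its derivatives are negligible on any smaller domain of the
same kind. We will shrink $c$ without further mention.

Fix an integer $m\geq 2$ and a bounded holomorphic function $p(t)$. Let $F^0$ be the map whose first two coordinates are
given by
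\begin{equation}\label{cover}
Z=w^m+p(t),\qquad \tilde Z=v^m+p^*(t),
\end{equation}
and whose other coordinates vanish. Its real slices are branched covers of a fixed plane, and it solves \eqref{flow}
whatever $p$ is.

\begin{prop}\label{goursat}
Let $\Psi(w,t)$ be a negligible map from $\D(20,c)$ to $\C^N$ with $\Psi(0,t)=0$. There is a real solution $F$ of
\eqref{flow} on $\D(3,c')$, for some $c'>0$, such that $F-F^0$ is negligible and
$$F=F^0+\Psi\quad\mbox{on }\{v=0\}.$$
\end{prop}
\begin{proof}
Let $I_w$ and $I_v$ denote integration from $0$ in $w$ and in $v$. We look for
$$F=F^0+\Psi+\Psi^*+I_wI_vU.$$
Then $F_{wv}=U$, and \eqref{flow} becomes an equation
$$U=P(I_vU,\,I_wU,\,\partial_tI_wI_vU)$$
in which $P$ is a cubic polynomial. The right hand side of \eqref{flow} is linear in $F_t$ and $p'=O(1/|t|)$, so the
coefficients of $P$ are $O(1/|t|)$. Its constant term is negligible because $F^0$ solves \eqref{flow}. Lemma \ref{fixed}
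provides a unique solution $U$, which is negligible. Equation \eqref{flow} is symmetric in $w$ and $v$, and thus $U^*$ is
also a solution. Therefore $U^*=U$ and $F$ is real.
\end{proof}

\section{Proof of Theorem A}\label{A}

We begin by choosing the path of the tip. We identify $\R^2$ with $\C$ through $Z$.

\begin{lemm}\label{path}
Let $K\subset\C$ be nonempty, compact, and connected. There is a bounded holomorphic function $p$ on $\{|\arg(-t)|<1\}$ whose
set of limit points, as $t\to0$ along the negative real axis, is $K$.
\end{lemm}
\begin{proof}
The $1/j$-neighborhood of $K$ is open and connected. Hence it contains a polygonal loop, based at a fixed point of $K$, that
passes within distance $1/j$ of every point of $K$. We run through these loops one after the other, the $j$-th one with
speed at most $1/j$ and for at least one unit of time. The result is a bounded Lipschitz path $\gamma:\R\to\C$, constant on
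$(-\infty,0]$, whose speed tends to zero and whose set of limit points at $+\infty$ is $K$. The function
$$\Gamma(\tau)=\pi^{-1/2}\int_{\R}e^{-(\tau-s)^2}\gamma(s)\,ds$$
is entire and bounded on $\{|\mathrm{Im}\,\tau|\leq1\}$, and $\Gamma(\tau)-\gamma(\tau)\to0$ as $\tau\to+\infty$. We take
$p(t)=\Gamma(-\log(-t))$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Take $p$ from Lemma \ref{path} and set
$$a(t)=\exp(-t^{-4}).$$
This function is negligible when $c\leq 1/4$ and positive for real $t$. On $\{v=0\}$ we prescribe
\begin{equation}\label{data}
Z=w^2+p,\quad Y=aw,\quad \tilde Z=p^*-I_w(a\sigma),\quad \tilde Y=I_w(2w\sigma),
\end{equation}
where $\sigma=I_wU$ and $U(w,t)$ is to be found. Then \eqref{null} holds, and \eqref{sigma} becomes
\begin{multline*}
4U=(1+\sigma^2)\Bigl(2a'w^2-ap'-2w\sigma\bigl((p^*)'-\partial_tI_w(aI_wU)\bigr)\\
-a\sigma\,\partial_tI_w(2wI_wU)\Bigr).
\end{multline*}
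This equation has the form required in Lemma \ref{fixed} on $\D(80,c)$, because its constant term $2a'w^2-ap'$ is
negligible. We obtain a negligible solution on $\D(20,c')$, and the recursion for its Taylor coefficients shows that it does
not depend on $v$. Proposition \ref{goursat}, with $m=2$, now gives a real solution $F$ of \eqref{flow} which satisfies
\eqref{data} and for which $F-F^0$ is negligible.

In the rest of the proof we consider the real slices on $\{|w|\leq2\}$ for $t$ close to zero. At $w=0$, \eqref{data} and the
fact that $F$ is real imply
$$Z=p,\quad Y=0,\quad Z_w=Z_v=Y_v=0,\quad Y_w=a,\quad Z_{ww}=2.$$
The functions $Z_w-2w$, $Z_v$, and $Y_v$ are negligible and vanish at $w=0$. Hence
\begin{equation}\label{small}
|Z_w-2w|+|Z_v|+|Y_v|\leq\eta(t)|w|,\qquad\mbox{where }\eta(t)\to0.
\end{equation}
In particular $|Z_w|\geq|w|$. Since $Y_w\neq0$ at $w=0$, the vector $F_w$ never vanishes. By Lemma \ref{conformal} the real
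slices are conformal immersions moving by mean curvature, and by Lemma \ref{lagrangian} they are Lagrangian.

On $\{|w|=2\}$ we have $|Z|>2$, and so we have a flow in $B_2(0)$. Let $L_t$ be the part in $B_1(0)$. For $t$ close to zero
the point $p(t)$ stays in a compact subset of the unit disc. The region $\{|w^2+p|\leq1\}$ is then a double cover of the
unit disc with one branch point, hence a disc, and $w$ stays away from zero on its boundary. Because $F-F^0$ tends to zero
with all derivatives, $L_t$ is also a disc.

On any region $\{|w|\geq\delta\}$, the flow is a two-valued graph over $\R^2$. All space and time derivatives of the
graphing function tend to zero, because $F-F^0$ is negligible and each derivative of $p$ grows at most like a power of
$1/|t|$. This proves (d). It also proves that $S\subset K$, since the distance from $p(t)$ to $K$ tends to zero.

At $w=0$ the tangent plane is $\{Z=0\}$, the induced metric is $a^2|dw|^2$, and the normal part of $F_{ww}$ has
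$Z$-component equal to $2$. Therefore the second fundamental form at the point $p(t)\in\R^2$ has norm at least a constant
times $a(t)^{-2}$. Every point of $K$ is a limit point of $p(t)$, and (a) follows.

Next we estimate the angle. By \eqref{forms} and conformality,
$$\cos\theta=\frac{|Z_w|^2+|Y_w|^2-|Z_v|^2-|Y_v|^2}{|Z_w|^2+|Y_w|^2+|Z_v|^2+|Y_v|^2}.$$
Thus \eqref{small} gives $\cos\theta\geq1-2\eta(t)^2$, which proves (b).

Finally, the area measure of $F^0$ in $B_2(0)$ is exactly twice that of $\R^2$, and so the area measure of $F$ converges to
it. This bounds the area ratios by $2+o(1)$ for radii larger than any fixed positive number. For smaller radii we use (b)
and apply Lemma \ref{gap}, with $k=2$, to the balls $B_1(z)$ with $|z|<1$. This proves (c).
\end{proof}

\section{Examples in Codimension One}\label{examples}

The parabola can be replaced by Enneper's surface.

\begin{thm}
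Let $K$ be a nonempty compact connected subset of the open unit disc in $\R^2\times\{0\}$. There is a mean curvature flow of
immersed discs in the unit ball of $\R^3$ which converges to the plane with multiplicity three, is smooth up to $t=0$ near
the boundary, and has singular set $K$.

Consequently, for every $n\geq2$ there is a mean curvature flow of immersed hypersurfaces in a ball of $\R^{n+1}$ that
converges to a hyperplane with multiplicity three and is singular at every point of it.
\end{thm}
\begin{proof}
We use coordinates $(Z,\tilde Z,x_3)$, for which the metric is $dZ\,d\tilde Z+dx_3^2$, and we take $p$ and $a$ as before.
Let $F$ be the solution given by Proposition \ref{goursat}, with $m=3$, that on $\{v=0\}$ equals
$$\Phi(w,t)=\bigl(w^3+p,\ p^*-3a^2w,\ \tfrac32aw^2\bigr).$$
Since $\Phi_w\cdot\Phi_w=-9a^2w^2+9a^2w^2=0$, Lemma \ref{conformal} applies.

We check that the real slices are immersions. Where $|w|\geq|t|$ this holds because $Z_w-3w^2$ is negligible. For
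$r\leq|t|$, let $\mu(r)$ be the supremum of $|F_w|+|F_v|$ over $|w|,|v|\leq r$. We integrate \eqref{flow} in $v$ and use
$|F_t|\leq C/|t|$ to get
$$|F_w-\Phi_w|\leq C\mu(r)^2\quad\mbox{for }|w|,|v|\leq r.$$
Because $F$ is real, it follows that $\mu(r)\leq C(r^2+a^2)+C\mu(r)^2$. As $\mu(r)$ is small, we conclude that
$\mu(r)\leq2C(r^2+a^2)$. On the real slice we then have
$$|F_w-\Phi_w|\leq C(|w|^2+a^2)^2\quad\mbox{and}\quad|\Phi_w|\geq|w|^2+a^2,$$
and so $F_w\neq0$ when $t$ is close to zero.

At $w=0$ the tangent plane is horizontal, the induced metric is $9a^4|dw|^2$, and $(x_3)_{ww}=3a$. Hence the second
fundamental form at $p(t)$ has norm at least a constant times $a^{-3}$. The remaining assertions follow as in the proof of
Theorem A, and the last statement follows by taking a product with $\R^{n-2}$.
\end{proof}

\section{Proof of Theorem B}\label{B}

We will use the following consequence of the localized monotonicity formula \cite[Chapter 4]{ecker} and White's regularity
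theorem \cite{white}. There is a universal $\eta\in(0,1/10)$ with this property. Consider a smooth flow of surfaces in a
small ball $B_\rho(z)$ during $[t,0)$, with $|t|/\rho^2$ small. If the initial surface has area at most $(1+\eta)\pi s^2$ in
every ball of radius $s\leq\rho$ centered in $B_\rho(z)$, then $z$ is not singular.

We fix this $\eta$ and take $c$ and $\varepsilon$ from Lemma \ref{gap}. Radii are always assumed so small that the balls
near $S$ are $\varepsilon$-Euclidean. Suppose that $\Theta(u,r)\leq3/2$. Then Lemma \ref{gap}, applied with $k=1$ to
$\Sigma_r(u)$ in the ball $B_{19r/20}(z)$, gives
\begin{equation}\label{flat}
\H^2\bigl(\Sigma_r(u)\cap B_s(z)\bigr)\leq(1+\eta)\pi s^2\quad\mbox{for all }z\in B_{r/20}(u),\ s\leq cr/2.
\end{equation}

The first step is to find a tip at every late time.

\begin{prop}\label{persist}
Under the hypotheses of Theorem B, let $A$ be a nonempty open and closed subset of $S$, and let $\delta>0$. For every
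sufficiently small $r$, and all $t$ sufficiently close to zero, there is $u\in L_t$ within distance $\delta$ of $A$ with
$\Theta(u,r)>3/2$.
\end{prop}
\begin{proof}
Decrease $\delta$ so that the closed $2\delta$-neighborhood of $A$ is a compact subset of $\O$ that does not meet
$S\setminus A$. Let $W$ be the closed $\delta$-neighborhood of $A$. The curvature of the flow is uniformly bounded near
$\partial W$.

Fix $r$ much smaller than $\delta$ and set $\rho=cr/1000$. Suppose there are times $t$ arbitrarily close to zero for which
$\Theta(u,r)\leq3/2$ at every point $u$ of the compact set $G=L_t\cap W$. We fix one such $t$ and show that no point of $A$
is singular. To do so, we construct a manifold in which the sheets of $G$ are pulled apart, and we lift the flow to it.

For $u,u'\in G$, write $u\sim u'$ if $d(u,u')<2\rho$ and $u'\in\Sigma_r(u)$. We claim that this forces
$u'\in\Sigma_{100\rho}(u)$. Otherwise $\Sigma_{100\rho}(u)$ and $\Sigma_{98\rho}(u')$ would be disjoint subsets of
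$\Sigma_r(u)\cap B_{100\rho}(u)$. By Lemma \ref{gap} their total area would be at least $(1-\eta)\pi(100^2+98^2)\rho^2$,
which contradicts \eqref{flat}. It follows that $\sim$ is an equivalence relation on $G\cap B_\rho(z)$ for every point $z$.

Let $N$ be obtained from the disjoint union of the balls $B_\rho(u)$, $u\in G$, by gluing $B_\rho(u)$ to $B_\rho(u')$ along
their whole intersection when $u\sim u'$. Each ball embeds in $N$, and two balls that are not glued are disjoint in $N$.
Hence $N$ is a Hausdorff manifold with a local isometry to the ambient space. Sending $u$ to the center of its ball lifts
$G$ continuously to a compact set $\hat G\subset N$. The closed $\rho/2$-neighborhood $N_0$ of $\hat G$ is compact.

We let the points of $G$ move with velocity $H$ and lift this motion to $N$. We claim that the lift remains in $N_0$, and
therefore exists, for all $s\in[t,0)$. If not, there is a first time at which it reaches a point $\xi$ at distance $\rho/2$
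from $\hat G$. The ball $B_{\rho/4}(\xi)\subset N$ is isometric to an ambient ball and does not meet $\hat G$. The boundary
points of $G$ move a distance at most $C|t|$, and so they never enter it. In this ball the function
$$d(\cdot,\xi)^2+6(s-t)$$
is a strict supersolution of the heat equation along the flow. The maximum principle gives $6|t|\geq\rho^2/16$, which is
false for $t$ close to zero. This proves the claim.

Now fix $z\in A$. The part of the flow that does not come from $G$ is a flow in $B_{\delta/2}(z)$ which is empty at time
$t$. By the same maximum principle it never enters $B_{\rho/4}(z)$. Every point of $N_0$ that lies over $B_{\rho/4}(z)$
belongs to an isometric copy of $B_{\rho/4}(z)$ in $N$, and distinct copies are disjoint. Thus the flow in
$B_{\rho/4}(z)\times[t,0)$ splits into finitely many flows, one for each copy. At time $t$ each of them is contained in
some $\Sigma_r(u)$ and so satisfies \eqref{flat}. Hence $z$ is not singular, which is a contradiction.
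\end{proof}

The second step counts tips on a single surface and does not involve the flow.

\begin{prop}\label{count}
Given $\Lambda$ and $g$ there is $J_0$ with the following property. Let $L^i$ be Lagrangian surfaces with
$|\theta|\leq1/i$, genus at most $g$, and area ratios bounded by $\Lambda$, properly immersed in $1/i$-Euclidean balls
$B_{2R^i}(z^i)$ with $R^i\leq 1/2$. Suppose there are points $u^i_1,\ldots,u^i_J$ of $L^i$, at positive distances
$\rho^i_j$ from $z^i$, such that
$$\rho^i_1/R^i\to0,\qquad \rho^i_{j+1}/\rho^i_j\to0,\qquad \Theta(u^i_j,\rho^i_j/10)>3/2.$$
Then $J\leq J_0$.
\end{prop}
\begin{proof}
We omit the index $i$, take it to be large, and pass to subsequences when needed. Balls are centered at $z^i$, and their
radii are perturbed slightly so that their boundaries are transverse to $L$.

After rescaling by $1/\rho_j$, the surfaces converge to a holomorphic chain $C_j$ in $\C^2$. Its densities $d_j$ at the
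origin and $d_j'$ at infinity are integers with $d_j\leq d_j'\leq\Lambda$, and Lemma \ref{gap} implies $d_{j+1}'\leq d_j$.
Thus $d_j=d_j'$ for all but at most $\Lambda$ indices. We discard these indices and assume that every $C_j$ is a sum of lines
through the origin.

Define $I_j$ and $I_j^+$ to be the unions of those components of
$$L\cap\bar B_{\rho_j/4}\quad\mbox{and}\quad L\cap\bar B_{9\rho_j},$$
respectively, that meet $B_{\rho_j/8}$. Define $E_j$ and $E_j^+$ to be the unions of those components of
$$L\cap(\bar B_R\setminus B_{4\rho_j})\quad\mbox{and}\quad L\cap(\bar B_R\setminus B_{\rho_j/9}),$$
respectively, that meet both $\partial B_{R/4}$ and $\partial B_{R/2}$. We obtain two chains of compact surfaces
$$\ldots\subset I_{j+1}^+\subset I_j\subset I_j^+\subset\ldots\quad\mbox{and}\quad
\ldots\subset E_j\subset E_j^+\subset E_{j+1}\subset\ldots$$
We say that an inclusion is {\em essential} if it increases the total genus, or if two components of the smaller surface lie
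in the same component of the larger one.

\begin{lemm}
The number of essential inclusions in the two chains is bounded in terms of $\Lambda$ and $g$.
\end{lemm}
\begin{proof}
The total genus is nondecreasing along each chain and is at most $g$. It remains to count how often components merge.

By \eqref{lower} and the area bound, each surface in the second chain has at most $C\Lambda$ components. Every component
contains a path that joins $\partial B_{R/4}$ to $\partial B_{R/2}$ and stays between these spheres. Hence it contains a
component of the preceding surface. The number of components is therefore nonincreasing, and it drops at each merger.

In the first chain the number of components is also bounded. After rescaling by $1/\rho_j$, each component $P$ of $I_j$ or
$I_j^+$ converges to a holomorphic chain in a ball which is supported in $C_j$. This chain is a sum of flat discs, and its
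total multiplicity $m(P)$ is at least one by \eqref{lower}. If $P_1,\ldots,P_k$ are the components of the preceding surface
that lie in $P$, then
$$m(P_1)+\ldots+m(P_k)\leq m(P).$$
This is clear for $I_j\subset I_j^+$, and for $I_{j+1}^+\subset I_j$ it follows from Lemma \ref{gap} applied to $P$. Thus the
integer $\sum_P m(P)^2$ is nondecreasing along the chain and increases at each merger. It is at most $\Lambda^2$.
\end{proof}

It now suffices to show that, for every $j$, one of the inclusions $I_j\subset I_j^+$ and $E_j\subset E_j^+$ is essential. We
fix $j$ and rescale so that $\rho_j=1$.

Let $X$ be the union of the components of $L\cap(\bar B_R\setminus B_4)$ that are contained in $B_{R/2}$. We claim that
$X\subset B_8$. Write $\re\Omega=d\alpha$ in $B_R$, with $|\alpha|\leq C$ on $B_6$, and take a cutoff function $\chi$ that
vanishes on $B_5$ and equals one outside $B_6$. Then
$$\int_X\chi\,\re\Omega=-\int_Xd\chi\wedge\alpha\leq C\Lambda,$$
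and so $X$ has bounded area. By \eqref{lower} it lies in a ball of bounded radius. Its limit outside $\bar B_4$ is then a
bounded holomorphic chain supported in a union of lines, and hence is zero. The claim follows.

Consider the union of $L\cap(\bar B_4\setminus B_{1/4})$, of $X$, and of the components of $L\cap\bar B_{1/4}$ that do not
belong to $I_j$. Let $V$ be the component of this union that contains $u_j$. It is a compact surface in
$B_8\setminus B_{1/8}$ whose interior is disjoint from $I_j$ and $E_j$. Each of its boundary circles is a boundary circle of
either $I_j$ or $E_j$, and we call it {\em inner} or {\em outer} accordingly.

Being connected, $V$ lies close to a single line of $C_j$. Let $f:V\to\C\setminus\{0\}$ be the orthogonal projection onto
this line, and let $D$ be the disc of radius $1/9$ centered at $f(u_j)$. Each component of $f^{-1}(D)$ is mapped properly to
$D$. Any sequence of such components subconverges to a nonnegative multiple of a flat disc, and the multiplicity is the limit
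of the degrees. Hence all the degrees are nonnegative. The component that contains $u_j$ also contains $\Sigma_{1/10}(u_j)$,
so its area exceeds $3\pi/200>\pi/81$ and its degree is at least two.

Let $d\geq2$ be the sum of these degrees. Since $f$ is bounded and omits zero, the outer circles have total winding number
$d$ about zero and the inner circles have total winding number $-d$. In particular, circles of both kinds exist.

The surface $V$ is not an annulus. If it were, we could write $f=h^d$ for a continuous map $h$ whose boundary circles have
winding numbers $\pm1$. Then $h$ would have degree one over each of the $d$ discs that the $d$-th power maps onto $D$. But
over one of these discs its degree is a sum of nonnegative integers, one of which is at least two.

Therefore $V$ has positive genus, or two inner circles, or two outer circles. In the first two cases, attaching $V$ to $I_j$
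increases the genus or joins two components. Since $I_j\cup V\subset I_j^+$, the inclusion $I_j\subset I_j^+$ is essential. In
the last case the same reasoning applies to $E_j\cup V\subset E_j^+$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Suppose the theorem fails for some $\Lambda$ and $g$. Then for every large $i$ there is a flow with $|\theta|\leq1/i$ whose
singular set $S$ is compact and has infinitely many components. Such a set splits into two nonempty open and closed subsets,
one of which again has infinitely many components. Hence $S$ contains infinitely many disjoint nonempty open and closed
subsets $A_1,A_2,\ldots$

By Proposition \ref{persist} there are times $t_l\to0$, radii $r_l\to0$, and points $u_{k,l}\in L_{t_l}$ for $k\leq l$, such
that
$$d(u_{k,l},A_k)\leq1/l\quad\mbox{and}\quad\Theta(u_{k,l},r_l)>3/2.$$
It follows from \eqref{flat} that $\Theta(u_{k,l},r)>3/2$ whenever $r$ is small and $r\geq2r_l/c$. After passing to a
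subsequence in $l$, each $u_{k,l}$ converges to a point $z_k\in A_k$. The points $z_k$ are distinct, and so they accumulate
at some $z^i\in S$.

Choose $R^i$ so small that $B_{2R^i}(z^i)$ is a $1/i$-Euclidean ball in $\O$. Next, choose $J_0+1$ of the points $z_k$, all
different from $z^i$, so that the first is within distance $R^i/i$ of $z^i$ and each of the others is at least $i$ times
closer to $z^i$ than the preceding one. For $l$ large, depending on $i$, the surfaces $L^i=L_{t_l}$ and the corresponding
points $u_{k,l}$ contradict Proposition \ref{count}.
\end{proof}

\appendix

\section{ }

The following lemma is of Cauchy-Kovalevskaya-Goursat type, and its proof uses a Banach algebra of power series in the manner
of Wagschal \cite{wag}. What matters for us is that the solution exists on a polydisc that does not shrink as $t\to0$,
although the coefficients blow up.

\begin{lemm}\label{fixed}
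Let $P$ be a vector-valued polynomial whose coefficients are holomorphic and $O(1/|t|)$ on $\D(R,c)$, and whose constant term
is negligible. Let $V_1,\ldots,V_q$ be operators, each of the form
$$U\mapsto IU\quad\mbox{or}\quad U\mapsto\partial_tI_w(b\,IU),$$
where $I$ is $I_w$ or $I_v$ and $b$ is bounded and holomorphic on $\D(R,c)$. Then, for some $c'>0$, the equation
$$U=P(V_1U,\ldots,V_qU)$$
has a unique holomorphic solution on $\D(R/4,c')$, and this solution is negligible.
\end{lemm}
\begin{proof}
Each $V_i$ raises the order of vanishing in $(w,v)$. Hence the equation determines recursively the Taylor coefficients of $U$
in $(w,v)$ as holomorphic functions of $t$. This proves uniqueness, and it shows that solutions constructed near different
times agree.

Fix a small negative $t_0$. Set $M=1/|t_0|$ and $r=R/2$, and write $t=t_0(1+c\tau/4)$. Constants will not depend on $t_0$.
For a series $f=\sum f_{jlk}w^jv^l\tau^k$ define
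$$\|f\|=\sum|f_{jlk}|\,r^{j+l}\binom{j+k}{k}^{-1}.$$
The series with finite norm form a Banach algebra, because
$$\binom{j+k}{k}\binom{j'+k'}{k'}\leq\binom{j+j'+k+k'}{k+k'}.$$
By the Cauchy estimates, a holomorphic function bounded by one on $\{|w|,|v|<R,\ |\tau|<2\}$ has norm at most $8$.
Conversely, since $\binom{j+k}{k}\leq2^{j+k}$, we have
\begin{equation}\label{sup}
|f|\leq\|f\|\quad\mbox{for }|w|,|v|\leq R/4,\ |\tau|\leq1/2.
\end{equation}

The operators $I_w$ and $I_v$ multiply the norm of the monomial $w^jv^l\tau^k$ by $r/(j+k+1)$ and $r/(l+1)$, respectively.
The operator $\partial_\tau I_w$ multiplies it by $r$ when $k\geq1$. In particular $\partial_tI_w$ is bounded, with norm at
most $CM$.

We write the equation as $U=U_0+\mathcal LU+\mathcal N(U)$, where $U_0$ is the constant term and $\mathcal L$ is the linear
part. Then
$$\mathcal L=T_1I_w+T_2I_v,$$
where $T_1$ and $T_2$ have norm at most $CM^2$ and preserve divisibility by every monomial $w^jv^l$. Expand $\mathcal L^m$
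and consider a term with $j$ factors $T_1I_w$ and $m-j$ factors $T_2I_v$. The $i$-th factor $T_1I_w$ to be applied acts on a
series divisible by $w^{i-1}$, and similarly for $T_2I_v$. Hence the term has norm at most $(CM^2)^m/(j!\,(m-j)!)$. Summing
over all terms, we obtain
$$\|\mathcal L^m\|\leq\frac{(4CM^2)^m}{m!}\quad\mbox{and so}\quad\|(1-\mathcal L)^{-1}\|\leq e^{4CM^2}.$$

On the other hand, $\|U_0\|\leq e^{-\delta M^4}$ for some $\delta>0$, and on the unit ball
$$\|\mathcal N(U)-\mathcal N(U')\|\leq M^C(\|U\|+\|U'\|)\,\|U-U'\|.$$
Therefore, when $M$ is large, the map $U\mapsto(1-\mathcal L)^{-1}(U_0+\mathcal N(U))$ is a contraction of the ball of radius
$e^{-\delta M^4/2}$. The discs $\{|\tau|<1/2\}$ cover a sector as $t_0$ varies, and the lemma follows from \eqref{sup}.
\end{proof}

\section{ }

When the angle is small but not zero, the area ratios are only approximately monotone, and the errors could add up over many
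scales. The next lemma, proven by a standard compactness and iteration argument, shows that they cannot carry the area ratio
from one integer to the next.

\begin{lemm}\label{gap}
Given $\Lambda\geq1$ and $\eta\in(0,1/2)$, there are $c,\varepsilon\in(0,1)$ with the following property. Let $L$ be a
Lagrangian surface with $|\theta|\leq\varepsilon$, properly immersed in an $\varepsilon$-Euclidean ball $B_r(z)$.
\begin{itemize}
\item[a)] If $\H^2(L)\leq(k+3/4)\pi r^2$ for some integer $0\leq k\leq\Lambda$, then
$$\H^2(L\cap B_s(z))\leq(k+\eta)\pi s^2\quad\mbox{for all }s\leq cr.$$
\item[b)] If $z\in L$, then $\H^2(L)\geq(1-\eta)\pi r^2$.
\end{itemize}
\end{lemm}
\begin{proof}
We may assume that $r=1$. There is $c$ such that every holomorphic chain in $B_1(0)$ with area at most $(k+3/4)\pi$ has area
ratio at most $k+\eta/2$ in $B_{2c}(0)$. Otherwise, compactness and monotonicity would produce a holomorphic chain whose
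density at the origin lies between $k+\eta/2$ and $k+3/4$, and densities are integers.

By the compactness property recalled in Section \ref{prelim}, the inequality in a) then holds for $c^2\leq s\leq c$ provided
$\varepsilon$ is small. In particular, the hypothesis of a) holds again in $B_c(z)$, and we can iterate. Part b) follows from
the same compactness property, because the limit chain passes through the center of the ball and so has area at least $\pi$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{almgren} F. J. Almgren, Jr., Almgren's big regularity paper, {\bf World Scientific Monograph Series in
Mathematics, 1}, 2000.

\bibitem{BK} R. Bamler and B. Kleiner, On the multiplicity one conjecture for mean curvature flows of surfaces,
arXiv:2312.02106.

\bibitem{brakke} K. Brakke, The motion of a surface by its mean curvature, {\bf Mathematical Notes, 20}, Princeton
University Press, 1978.

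\bibitem{CL1} J. Chen and J. Li, Mean curvature flow of surface in 4-manifolds, {\bf Adv. Math. 163} (2001), 287--309.

\bibitem{CL2} J. Chen and J. Li, Singularity of mean curvature flow of Lagrangian submanifolds, {\bf Invent. Math. 156}
(2004), 25--51.

\bibitem{ecker} K. Ecker, Regularity theory for mean curvature flow, {\bf Progress in Nonlinear Differential Equations and
their Applications, 57}, Birkh\"auser, 2004.

\bibitem{HL} R. Harvey and H. B. Lawson, Calibrated geometries, {\bf Acta Math. 148} (1982), 47--157.

\bibitem{HR} F. H\'elein and P. Romon, Weierstrass representation of Lagrangian surfaces in four-dimensional space using
spinors and quaternions, {\bf Comment. Math. Helv. 75} (2000), 668--680.

\bibitem{jones} B. F. Jones, Jr., A fundamental solution for the heat equation which is supported in a strip, {\bf J. Math.
Anal. Appl. 60} (1977), 314--324.

\bibitem{joyce} D. Joyce, Conjectures on Bridgeland stability for Fukaya categories of Calabi-Yau manifolds, special
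Lagrangians, and Lagrangian mean curvature flow, {\bf EMS Surv. Math. Sci. 2} (2015), 1--62.

\bibitem{JLT} D. Joyce, Y.-I. Lee, and M.-P. Tsui, Self-similar solutions and translating solitons for Lagrangian mean
curvature flow, {\bf J. Differential Geom. 84} (2010), 127--161.

\bibitem{king} J. King, The currents defined by analytic varieties, {\bf Acta Math. 127} (1971), 185--220.

\bibitem{LS} Y. Li and G. Sz\'ekelyhidi, Singularity formations in Lagrangian mean curvature flow, arXiv:2410.22172.

\bibitem{LSS} J. Lotay, F. Schulze, and G. Sz\'ekelyhidi, Neck pinches along the Lagrangian mean curvature flow of surfaces,
arXiv:2208.11054.

\bibitem{neves} A. Neves, Singularities of Lagrangian mean curvature flow: zero-Maslov class case, {\bf Invent. Math. 168}
(2007), 449--484.

\bibitem{NT} A. Neves and G. Tian, Translating solutions to Lagrangian mean curvature flow, {\bf Trans. Amer. Math. Soc. 365}
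(2013), 5655--5680.

\bibitem{openai} OpenAI, A codimension-one bound for the singular set of a stationary integral varifold, preprint (2026),
github.com/openai/math.

\bibitem{SS} M. Stolarski and W.-B. Su, Finite-time singularities of Lagrangian mean curvature flow with quantitatively
precise dynamics, arXiv:2607.03152.

\bibitem{gabor} G. Sz\'ekelyhidi, Generic neck pinch singularities along 2D Lagrangian mean curvature flow, arXiv:2602.15771.

\bibitem{TY} R. Thomas and S.-T. Yau, Special Lagrangians, stable bundles and mean curvature flow, {\bf Comm. Anal. Geom. 10}
(2002), 1075--1113.

\bibitem{tych} A. Tychonoff, Th\'eor\`emes d'unicit\'e pour l'\'equation de la chaleur, {\bf Mat. Sb. 42} (1935), 199--216.

\bibitem{wag} C. Wagschal, Le probl\`eme de Goursat non lin\'eaire, {\bf J. Math. Pures Appl. 58} (1979), 309--337.

\bibitem{wang} M.-T. Wang, Mean curvature flow of surfaces in Einstein four-manifolds, {\bf J. Differential Geom. 57} (2001),
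301--338.

\bibitem{strat} B. White, Stratification of minimal surfaces, mean curvature flows, and harmonic maps, {\bf J. Reine Angew.
Math. 488} (1997), 1--35.

\bibitem{white} B. White, A local regularity theorem for mean curvature flow, {\bf Ann. of Math. (2) 161} (2005), 1487--1519.

\end{thebibliography}

\end{document}
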